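\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\pn}[1]{\left\|#1\right\|_{\mathbb P}}

\begin{document}
\title{On the classical limit of the $\Phi^4_3$ quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
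\subjclass{Primary 81T08, 81Q20; Secondary 60H30}
\keywords{Classical limit, Hepp's method, renormalization, stochastic localization}

\begin{abstract}
Hepp's theorem describes the evolution of a coherent state, as $\hbar\to0$,
by a classical trajectory and the linearized flow around it. For
self-interacting relativistic fields it has been available only in one space
dimension. We prove it for the renormalized $\Phi^4$ theory in two space
dimensions, uniformly in the ultraviolet and volume cutoffs, and hence for
every continuum and infinite volume limit. The classical data are smooth,
compactly supported and of any size, and the times are arbitrary. Polynomial
observables converge to their values on the solution of the cubic
Klein--Gordon equation, and the fluctuations converge to the quantized
linearized equation. The proof follows the interacting ground state along the
classical orbit. Its main ingredient is a coupling of the Euclidean $\Phi^4_3$
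field in a large external field with a Gaussian field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In 1974 Hepp \cite{Hepp} showed how classical equations of motion and their
linearizations arise from quantum correlation functions as $\hbar\to0$. His
examples included the spatially cut off $P(\Phi)_2$ field, and Donald
\cite{Donald} removed the spatial cutoff. Driver and Tong \cite{DT} extended
the method to polynomial observables for one degree of freedom and left
infinitely many degrees of freedom for later work.

In this paper we treat the $\Phi^4$ theory in $2+1$ dimensions, which was
constructed in \cite{Glimm,GJ,FO,MS,BFS}. Here Wick ordering no longer
suffices. The mass needs a further infinite renormalization, and the
Hamiltonian does not act on Fock space even in finite volume. Hepp's
expansion of the Hamiltonian in powers of $\sqrt\hbar$ is therefore not
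available. We show that his conclusion holds nevertheless.

\subsection{Basic Setup}

Let $0<\eps\le1\le L$ with $L/\eps\ge3$ an integer, and let
$\Lambda=(\eps\Z/L\Z)^2$ with $\int_\Lambda:=\eps^2\sum_\Lambda$. Inner
products, norms and kernels refer to this measure, and $\nabla$, $\Delta$ are
the nearest neighbor difference operators. Test functions are real valued. An
element of $C_c^\infty(\R^2)$ is regarded as a function on $\Lambda$ by
restriction, once $L$ is large.

On $L^2(\R^\Lambda)$ let $\varphi(f)$ be multiplication by
$\langle\varphi,f\rangle$ and let $\pi(f):=-i\partial_f$, so that
$[\varphi(f),\pi(g)]=i\langle f,g\rangle$. The physical fields are
$\Phi:=\sqrt\hbar\,\varphi$ and $\Pi:=\sqrt\hbar\,\pi$. We write
$\langle A\rangle_\psi:=\langle A\psi,\psi\rangle$.

\begin{definition}[Renormalized Hamiltonian]
Let $C^\Lambda$ be the Green function of $-\partial_\tau^2-\Delta+1$ on
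$\R\times\Lambda$ and set
\[
a:=C^\Lambda(0),\qquad b:=6\int_{\R\times\Lambda}(C^\Lambda)^3 .
\]
The \textbf{$\Phi^4_3$ Hamiltonian} is
\begin{equation}\label{e.H}
H_\hbar:=\int_\Lambda\Big(\tfrac12\Pi^2+\tfrac12|\nabla\Phi|^2+\tfrac12\Phi^2
+\tfrac14\Phi^4+\tfrac12(\hbar^2b-3\hbar a)\Phi^2\Big)-\mathrm{const},
\end{equation}
where the constant makes the lowest eigenvalue zero. The positive normalized
ground state is $\Omega_\Lambda$. The Heisenberg fields are
$\Phi(t,f):=e^{itH_\hbar/\hbar}\Phi(f)e^{-itH_\hbar/\hbar}$, and likewise
$\Pi(t,f)$.
\end{definition}

These are the usual counterterms \cite{BFS}. As $\eps\to0$, $a$ diverges like
$1/\eps$ and $b$ like $\log(1/\eps)$. [Any positive mass and coupling constant
reduce to Eq.~\eqref{e.H} by scaling.]

\begin{definition}[Coherent states]
The \textbf{Weyl operators} are
\[
U_\hbar(u_0,u_1):=\exp\Big(\frac i\hbar\big(\Phi(u_1)-\Pi(u_0)\big)\Big).
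\]
We fix $u_0,u_1\in C_c^\infty(\R^2)$ and let
$\psi_\hbar:=U_\hbar(u_0,u_1)\Omega_\Lambda$.
\end{definition}

Let $u$ be the global smooth solution on $\R\times\R^2$ of
\begin{equation}\label{e.KG}
\ddot u-\Delta u+u+u^3=0,\qquad u(0)=u_0,\quad\dot u(0)=u_1,
\end{equation}
and let $\mathcal E:=\int(\frac12u_1^2+\frac12|\nabla u_0|^2+\frac12u_0^2
+\frac14u_0^4)$ be its energy. Let $u_\Lambda$ solve the same problem on
$\R\times\Lambda$. The \textbf{fluctuation fields} are
\[
\xi_\hbar(t;f,g):=\frac{\Phi(t,f)-\langle u_\Lambda(t),f\rangle}{\sqrt\hbar}
+\frac{\Pi(t,g)-\langle\dot u_\Lambda(t),g\rangle}{\sqrt\hbar}.
\]

\begin{definition}[Linearized field]
Let $\varphi_0,\pi_0$ be the time zero free fields of mass one on $\R^2$, with
Fock vacuum $\Omega$. Let $\zeta$ be the operator valued solution of
\begin{equation}\label{e.lin}
\ddot\zeta-\Delta\zeta+\zeta+3u^2\zeta=0,\qquad
\zeta(0)=\varphi_0,\quad\dot\zeta(0)=\pi_0,
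\end{equation}
and set $\xi_0(t;f,g):=\zeta(t,f)+\dot\zeta(t,g)$. Explicitly,
$\xi_0(t;f,g)=\varphi_0(\dot z(0))-\pi_0(z(0))$, where $z$ is the classical
solution of the same linear equation with $z(t)=-g$ and $\dot z(t)=f$.
\end{definition}

\subsection{Main results}

\begin{notation}
The \textbf{joint limit} is the limit along any sequence with $\hbar\to0$,
$\eps\to0$ and $L\to\infty$. No relation between the three parameters is
assumed.
\end{notation}

\begin{theorem}[Hepp's theorem for $\Phi^4_3$]\label{t.main}
For all $t_1,\dots,t_k\in\R$ and $f_j,g_j\in C_c^\infty(\R^2)$ we have, in the
joint limit,
\begin{equation}\label{e.main}
\Big\langle e^{i\xi_\hbar(t_1;f_1,g_1)}\cdots e^{i\xi_\hbar(t_k;f_k,g_k)}
\Big\rangle_{\psi_\hbar}\longrightarrow
\Big\langle e^{i\xi_0(t_1;f_1,g_1)}\cdots e^{i\xi_0(t_k;f_k,g_k)}
\Big\rangle_{\Omega}.
\end{equation}
\end{theorem}

We next turn to unbounded observables. The mean energy of $\psi_\hbar$ contains
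the term $\frac12\hbar^2b\|u_0\|^2$, which diverges as $\eps\to0$ unless
$u_0=0$. We therefore first discard a high energy tail of vanishing norm. For
$g\in C_c^\infty(\R\times\R^2)$ let $\Phi[g]:=\int\Phi(t,g(t,\cdot))\,dt$ and
$u[g]:=\int ug$.

\begin{theorem}[Polynomial observables]\label{t.poly}
Let $E>\mathcal E$ and $\Psi_\hbar:=1_{[0,E]}(H_\hbar)\psi_\hbar$. In the joint
limit $\|\Psi_\hbar-\psi_\hbar\|\to0$, and for all
$g_1,\dots,g_k\in C_c^\infty(\R\times\R^2)$,
\begin{equation}\label{e.poly}
\big\|\Phi[g_1]\cdots\Phi[g_k]\Psi_\hbar-u[g_1]\cdots u[g_k]\Psi_\hbar\big\|
\longrightarrow0 .
\end{equation}
\end{theorem}

Since the parameters are unrelated, the cutoffs may be removed first.

\begin{corollary}[The theory without cutoffs]\label{c.cont}
For each small $\hbar>0$, the left side of Eq.~\eqref{e.main} and the
correlation function $\langle\Phi[g_1]\cdots\Phi[g_k]\rangle_{\Psi_\hbar}$ stay
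bounded as $\eps\to0$ and $L\to\infty$. Choose for each $\hbar$ any limit points
of these two quantities. As $\hbar\to0$ they converge to the right side of
Eq.~\eqref{e.main} and to $u[g_1]\cdots u[g_k]$ respectively. Here
$\xi_\hbar$ may be centered at $u$ in place of $u_\Lambda$.
\end{corollary}

\begin{remark}
The proof also approximates the evolved state in norm, see
Remark~\ref{r.norm}. It does not give a rate of convergence. Nor does it give
convergence of moments of the rescaled fields $\xi_\hbar$, which \cite{DT}
obtains for one degree of freedom. We neither prove nor use uniqueness of the
continuum limit.
\end{remark}

\subsection{Comparison with earlier work}

After \cite{Hepp,Donald}, the classical limit of self-interacting fields was
developed by Ammari and Zerzeri \cite{AZ}. Ammari, Malartre and Zerzeri
\cite{AMZ} recently obtained expansions to all orders. These last two papers
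require the interaction to be a function on the Gaussian space of the free
field, as it is for the spatially cut off $P(\Phi)_2$ model. The classical
limit and the fluctuations of the renormalized Nelson model were treated in
\cite{AF,FLLM}. In that model the divergence is a self-energy and there is a
unitary dressing transformation on Fock space. On the Euclidean side, Klose
and Mayorcas \cite{KM} proved a large deviation principle for the $\Phi^4_3$
measure on the torus. We know of no earlier result on the classical limit of
the real time $\Phi^4_3$ dynamics.

In \cite{Hepp,DT} the cubic and higher terms of the translated Hamiltonian are
estimated on Fock vectors. In our case their norms diverge with the cutoff. We
use as reference vector the exact ground state $\Theta_{u(t)}$ of the
translated Hamiltonian, as one does in adiabatic theory. The divergent terms
then enter only through $\frac d{dt}\Theta_{u(t)}$. The heart of the paper is
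the proof that the norm of this vector tends to its Gaussian value uniformly
in the cutoffs. This is a statement about the Euclidean measure in an external
field of size $\hbar^{-1/2}$.

To prove it we use Eldan's stochastic localization \cite{Eldan}, which is a
form of the Polchinski flow \cite{BBD}. The idea of bounding the conditional
covariances along this flow by the inequality of Ding, Song and Sun \cite{DSS}
and the skeleton inequalities \cite{BFS2,BFS} is due to Bauerschmidt and
Dagallier \cite{BD}. Solving the flow equation approximately and estimating
the remainder through a backward stochastic equation is in the spirit of
Gubinelli and Meyer \cite{GM}. In Section~\ref{s.coupling} we combine the two
ideas. The correlation inequality controls the large fields, and the estimate
for the remainder becomes linear.

\section{Background and Setup}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\hbar$, of all
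lattice parameters, of the scale parameter $s$ below and of the points
involved.

\subsection{Classical Setup}

\begin{lemma}\label{l.class}
On bounded time intervals $\|u_\Lambda\|_{H^3}+\|\dot u_\Lambda\|_{H^2}\lesssim1$,
and $\|u_\Lambda-u\|_\infty+\|\dot u_\Lambda-\dot u\|_2\to0$ uniformly as
$\eps\to0$ and $L\to\infty$.
\end{lemma}

\begin{proof}
The Sobolev inequalities hold uniformly in $\Lambda$, and conservation of
energy bounds the $H^1$ norm. We have
$\|v^3\|_{H^1}\lesssim\|v\|_{H^1}^2\|v\|_{H^2}$ and
$\|v^3\|_{H^2}\lesssim\|v\|_{H^2}^3$. The energy inequality and Gronwall's lemma
then give the $H^2$ bound and the $H^3$ bound in turn. The continuum solution
is smooth with compact spatial support, so its restriction solves the lattice
equation up to $O(\eps^2)$ in $L^2$. Hence the difference is $O(\eps^2)$ in
$H^1\times L^2$, and interpolation gives convergence in $L^\infty$.
\end{proof}

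\subsection{Quantum Mechanical Setup}

Write $H:=H_\hbar/\hbar=\frac12\int\pi^2+\mathcal W(\varphi)$. From here through
Section~\ref{s.ground}, $u$ denotes an arbitrary real function on $\Lambda$ with
\begin{equation}\label{e.ustar}
\|u\|_\infty+\|\nabla u\|_\infty\le u_* .
\end{equation}
Constants may depend on $u_*$, and $\hbar$ is small depending only on $u_*$.

\begin{notation}
Let $\bar u:=\hbar^{-1/2}u$, $j_u:=(1-\Delta)u+u^3$,
$\omega_u:=(1-\Delta+3u^2)^{1/2}$, and
\[
K_u:=\tfrac12\int_\Lambda\pi^2+\mathcal W(\varphi+\bar u)
-\hbar^{-1/2}\varphi(j_u)-E_u ,
\]
where $E_u$ makes the lowest eigenvalue zero. Let $\Theta_u$ be the positive
normalized ground state of $K_u$. Let $K_u^{-1}$ be the inverse on
$\Theta_u^\perp$, extended by $K_u^{-1}\Theta_u=0$.
\end{notation}

Thus $K_0=H$ and $\Theta_0=\Omega_\Lambda$. As $K_u$ is a Schr\"odinger operator
with a confining quartic potential, $\Theta_u$ is a Schwartz function which
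depends smoothly on $u$. The gradient of the potential of $K_u$ is
$\omega_u^2\varphi+N$, where
\begin{equation}\label{e.N}
N:=3\sqrt\hbar\,u(\varphi^2-a)+\hbar(\varphi^3-3a\varphi)
+\hbar^2b(\varphi+\bar u)
\end{equation}
is the \textbf{nonlinear force}. We write $N(f):=\int_\Lambda Nf$. The
derivative of $K_u$ with respect to $u$ in the direction $v$ is
$\hbar^{-1/2}N(v)$ plus a constant. Also
$[K_u,\pi(f)]=i(\varphi(\omega_u^2f)+N(f))$. Therefore
\begin{align}
\tfrac d{d\theta}\big|_{0}\Theta_{u+\theta v}
&=-\hbar^{-1/2}K_u^{-1}N(v)\Theta_u,\label{e.dTheta}\\
\pi(f)\Theta_u&=iK_u^{-1}\big(\varphi(\omega_u^2f)+N(f)\big)\Theta_u .
\label{e.piTheta}
\end{align}
Conjugation by $U_\hbar(u,v)$ translates $(\varphi,\pi)$ by $\hbar^{-1/2}(u,v)$,
so
\begin{equation}\label{e.conj}
U_\hbar(u,v)^*HU_\hbar(u,v)=K_u+\hbar^{-1/2}\big(\pi(v)+\varphi(j_u)\big)
+E_u+\frac{\|v\|^2}{2\hbar}.
\end{equation}

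\begin{lemma}[Fluctuation dynamics]\label{l.frame}
Let $U(t):=U_\hbar(u_\Lambda(t),\dot u_\Lambda(t))$. After multiplication by a
scalar phase, $\mathcal V(t):=U(t)^*e^{-itH}U(0)$ satisfies
$i\dot{\mathcal V}=K_{u_\Lambda(t)}\mathcal V$ when tested against Schwartz
functions. Moreover
\[
U(0)^*\xi_\hbar(t;f,g)U(0)=\mathcal V(t)^*\big(\varphi(f)+\pi(g)\big)\mathcal V(t).
\]
\end{lemma}

\begin{proof}
Up to a real scalar,
$iU^*\dot U=\hbar^{-1/2}(\pi(\dot u_\Lambda)-\varphi(\ddot u_\Lambda))$. The
generator of $\mathcal V$ is $U^*HU-iU^*\dot U$. Its linear terms cancel by
Eq.~\eqref{e.conj}, because $\ddot u_\Lambda=-j_{u_\Lambda}$. The last identity
is the translation property of $U(t)$.
\end{proof}

\subsection{Euclidean Setup}

For $\eps_0\le\eps$ and $\beta\ge1$ let $X:=(\eps_0\Z/\beta\Z)\times\Lambda$, with
$\int_X:=\eps_0\eps^2\sum_X$, Laplacian $\Delta_X$ and torus distance
$|\cdot|$. The first coordinate is the Euclidean time $\tau$. For $s\ge1$ and
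$h\in\R^X$ define the probability measure
\[
\nu_{s,h}(d\varphi)\propto\exp\Big(-\tfrac12\langle\varphi,(s-\Delta_X)\varphi\rangle
-\int_X\big(\tfrac\hbar4\varphi^4+\tfrac12(\hbar^2b-3\hbar a)\varphi^2\big)
+\langle h,\varphi\rangle\Big)d\varphi .
\]
Let $S_s(x-y)$ be the two point function of $\nu_{s,0}$ and let $C_s(x-y)$ be
the kernel of $(s-\Delta_X)^{-1}$. We use the following known inequalities.
They hold for $\varphi^4$ models with any ferromagnetic pair interaction.

\begin{theorem}[Correlation inequalities]\label{t.corr}
For every $h\in\R^X$,
\begin{equation}\label{e.DSS}
0\le\Cov_{\nu_{s,h}}(\varphi(x),\varphi(y))\le S_s(x-y).
\end{equation}
Moreover, with $S=S_s$ and with powers taken pointwise,
\begin{equation}\label{e.skel}
0\le\int\varphi(0)^3\varphi(\cdot)\,d\nu_{s,0}-3S(0)S+6\hbar\,S^3*S
\le54\hbar^2\big(S\cdot(S^2*S^2)\big)*S .
\end{equation}
\end{theorem}

Equation \eqref{e.DSS} is the FKG inequality together with
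\cite[Corollary 1.3]{DSS}, in the form stated for $\varphi^4$ models in
\cite[Section 2]{BD}. Equation \eqref{e.skel} consists of the first two
skeleton inequalities of \cite{BFS2}, see also \cite{BFS}.

Let $\mathbb P$ be the law of $w:=\varphi-\bar u$ under $\nu_{1,h}$ with
$h=\hbar^{-1/2}j_u$, where $u$ is extended to be constant in $\tau$. The
gradient of the action of $w$ is $(1-\Delta_X+3u^2)w+N$, with $N$ given by
Eq.~\eqref{e.N} evaluated at $w$.

The \textbf{Hamiltonian limit} is $\eps_0\to0$ followed by $\beta\to\infty$, at
fixed $\Lambda$ and $\hbar$. By the Trotter and Feynman--Kac formulas, the law
of $w_0:=w(0,\cdot)$ then tends to $\Theta_u^2$. For polynomials $A,A'$ on
$\R^\Lambda$ with real coefficients,
\begin{equation}\label{e.FK}
\E\big[A(w_0)A'(w_\tau)\big]\longrightarrow
\langle A\Theta_u,e^{-\tau K_u}A'\Theta_u\rangle
\end{equation}
locally uniformly in $\tau\ge0$. Since only this limit matters, we always
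assume that
\begin{equation}\label{e.adm}
|a-C_1(0)|+\Big|b-6\int_XC_1^3\Big|\le1 .
\end{equation}

\section{Bounds on Two Point Functions}

\begin{notation}
Let $\mu_s:=\min(\sqrt s,1/\eps)$ and
$\|f\|_{p,s}:=\|e^{\gamma\mu_s|\cdot|}f\|_{L^p(X)}$, where $\gamma>0$ is a small
absolute constant. Young's inequality holds for these norms. Let
\[
\cL_s^0f(x):=\int_XC_s(z)^3\big(f(x+z)-f(x)\big)dz .
\]
\end{notation}

\begin{lemma}\label{l.C}
For $s\ge1$,
\begin{enumerate}
\item $0<C_s(z)\lesssim(|z|\vee\eps)^{-1}e^{-\gamma\mu_s|z|}$,
\item $\|C_s\|_{p,s}\lesssim s^{\frac12-\frac3{2p}}$ for $1\le p\le\frac52$,
\item $|a-C_s(0)|\lesssim\sqrt s$ and $|b-6\int C_s^3|\lesssim\log2s$, and
\item $\|\cL_s^0C_s\|_{p,s}\lesssim s^{\frac12-\frac3{2p}}$ for $p=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $C_s=\int_0^\infty e^{-sr}k_r\,dr$, where the heat kernel $k_r$ is the
periodization of a product of three one dimensional kernels $k_r^\delta$ with
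spacings $\delta\in\{\eps_0,\eps\}$. Shifting the contour in the Fourier
integral by at most $1/\delta$ gives the standard bound
\[
|\nabla^lk_r^\delta(x)|\lesssim r^{-l/2}(r\vee\delta^2)^{-1/2}
e^{-c\min(x^2/r,\,|x|/\delta)},\qquad l=0,1.
\]
Integrating the product in $r$ and summing over images proves item 1. For small
$\gamma$ the same bound gives
$\|\nabla^lk_r\|_{p,s}\lesssim r^{-l/2}(r\wedge1)^{-\frac32(1-\frac1p)}e^{sr/2}$,
which proves item 2. Item 3 follows from Eq.~\eqref{e.adm}, since
$0\le-\partial_sC_s=C_s*C_s\le\|C_s\|_2^2\lesssim s^{-1/2}$.

Interpolating between $l=0$ and $l=1$ shows, for $p=1,2$, that
\[
\|C_s(\cdot+z)-C_s\|_{p,s}\lesssim s^{\frac12-\frac3{2p}}q(z),\qquad
q(z):=\min(1,\sqrt s|z|)^{1/4}e^{\gamma\mu_s|z|}.
\]
So item 4 follows from $\int C_s^3q\lesssim1$. For $s\le\eps^{-2}$ this is a
consequence of item 1. For larger $s$ the integral is at most
$\|C_s\|_\infty\|C_s\|_{2,s}^2\lesssim\eps^{-1}s^{-1/2}\le1$.
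\end{proof}

The next lemma repeats the argument of \cite{BFS,BD} in the norms we need.

\begin{lemma}\label{l.S}
For small $\hbar$ and all $s\ge1$,
\[
\|S_s-C_s\|_{\infty,s}+s^{3/2}\|S_s-C_s\|_{1,s}\lesssim\hbar .
\]
In particular $S_s$ satisfies item 2 of Lemma~\ref{l.C}, and
$S_1(0)\lesssim1/\eps$.
\end{lemma}

\begin{proof}
Call the left side $n(\hbar)$. For fixed $X$ and $s$ it is continuous in $\hbar$
and vanishes at $0$. It thus suffices to show that $n\le1$ implies
$n\lesssim\hbar$. If $n\le1$, then $\|S-C_s\|_{p,s}\le s^{-3/(2p)}$ for $S=S_s$,
so $S$ satisfies item 2 of Lemma~\ref{l.C}. Integration by parts and
Eq.~\eqref{e.skel} give
\begin{align*}
S-C_s={}&-\Big(3\hbar(S(0)-a)+\hbar^2\big(b-6\textstyle\int C_s^3\big)\Big)C_s*S
+6\hbar^2(\cL_s^0C_s)*S\\
&+6\hbar^2C_s*(S^3-C_s^3)*S-\hbar\,C_s*\vartheta,
\end{align*}
where $\vartheta$ is the middle expression in Eq.~\eqref{e.skel}. The first
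coefficient is $O(\hbar\sqrt s)$. Further,
\[
\|S^3-C_s^3\|_{1,s}\lesssim s^{-1/2},\qquad
\|S\cdot(S^2*S^2)\|_{1,s}\le\|S\|_{5/2,s}^5\lesssim s^{-1/2}.
\]
Hence each term is bounded in absolute value by $|k|*\rho*S$, where $k$ is $C_s$
or $\cL_s^0C_s$ and $\rho$ is a measure of weighted mass $O(\hbar\sqrt s)$. By
Young's inequality its $\|\cdot\|_{\infty,s}$ norm is $O(\hbar)$ and its
$\|\cdot\|_{1,s}$ norm is $O(\hbar s^{-3/2})$.
\end{proof}

\section{A Key Coupling}\label{s.coupling}

In this section we couple $w$ with a Gaussian field so that the difference is
$O(\sqrt\hbar)$ at every point, although each field has size $\eps^{-1/2}$. We
also compare the nonlinear force with its Gaussian counterpart at each scale.

\begin{notation}
Let $G_s:=(s-\Delta_X+3u^2)^{-1}$ and let $T_s:=G_sG_s=-\partial_sG_s$ be its
operator square. Set
\begin{gather*}
a_s(x):=a-G_s(x,x),\qquad b_s(x):=b-6\int G_s(x,z)^3dz,\\
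\cL_sf(x):=\int G_s(x,z)^3\big(f(z)-f(x)\big)dz .
\end{gather*}
For a kernel $K$ let $|K|(x):=\|K(x,\cdot)\|_{L^2(X)}$.
\end{notation}

\begin{lemma}\label{l.G}
The kernel $G_s$ decreases in $s$ and $0\le G_s\le C_s$. Moreover
\begin{gather*}
|a_s|\lesssim\sqrt s,\quad|b_s|\lesssim\log2s,\quad|\partial_sb_s|\lesssim s^{-1},
\quad|\cL_su|\lesssim1,\\
|\cL_sG_s|\lesssim s^{-1/4},\qquad\int|(\cL_sG_s)(x,y)|\,dy\lesssim s^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Positivity is the maximum principle, and it gives $T_s\ge0$. The resolvent
identity $G_s=C_s(1-3u^2G_s)$ gives $0\le C_s-G_s\lesssim s^{-1/2}$, and hence
$\int(C_s^3-G_s^3)\,dz\lesssim1$. So $\cL_s-\cL_s^0$ is bounded on $L^\infty$,
and $a_1,b_1$ are bounded. All the claims now follow from Lemma~\ref{l.C},
Eq.~\eqref{e.ustar} and $T_s(x,z)\lesssim s^{-1/2}$.
\end{proof}

\subsection{Stochastic localization}

Let $(\tilde B_s)_{s\ge1}$ be a standard Brownian motion in the finite
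dimensional space $L^2(X)$, independent of $w$, with $\tilde B_1=0$. Put
$h_s:=(s-1)w+\tilde B_s$. Let $\E_s$ and $\Cov_s$ denote conditioning on
$(h_r)_{r\le s}$, and define
\begin{align*}
m_s&:=\E_sw,&\Gamma_s(x,y)&:=\Cov_s(w(x),w(y)),\\
F_s&:=\E_sN,&Z_s(x,y)&:=\Cov_s(N(x),w(y)).
\end{align*}
By Bayes' formula the conditional law of $w$ is proportional to
\[
\exp\big(\langle h_s,w\rangle-\tfrac12(s-1)\|w\|^2\big)\,\mathbb P(dw).
\]
The process $B_s:=h_s-\int_1^sm_r\,dr$ is a Brownian motion in this filtration,
and It\^o's formula gives
\begin{equation}\label{e.filter}
dm_s=\Gamma_s\,dB_s,\qquad dF_s=Z_s\,dB_s,
\end{equation}
see \cite{Eldan,BBD}. The conditional law of $w+\bar u$ has the form
$\nu_{s,h}$. Therefore Eq.~\eqref{e.DSS} and Lemma~\ref{l.S} give the
deterministic bounds
\begin{equation}\label{e.Gamma}
0\le\Gamma_s(x,y)\le S_s(x-y),\qquad|\Gamma_s|+|G_s|\lesssim s^{-1/4}.
\end{equation}
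For fixed $X$ we have $\Gamma_s=O(1/s)$, so $m_\infty=w$ and $F_\infty=N$.
Integration by parts in the conditional law gives
\begin{equation}\label{e.ibp}
m_s=G_s(h_s-F_s),\qquad\Gamma_s=G_s-G_sZ_s .
\end{equation}
A second integration by parts shows, for $x,y$ neither equal nor adjacent, that
\begin{equation}\label{e.ibp2}
\Cov_s(N(x),N(y))=(G_s^{-1}\Gamma_sG_s^{-1})(x,y).
\end{equation}

The Gaussian counterparts of $m_s$ and $F_s$ are
\[
W_s:=\int_1^sG_r\,dB_r,\qquad F_s^0:=3\sqrt\hbar\,u\,(W_s^2-a_s).
\]
The covariance of $W_s$ is $G_1-G_s$. We write $\pn{\zeta}:=(\E|\zeta|^2)^{1/2}$.

\subsection{The coupling estimate}

\begin{theorem}\label{t.coupling}
For all $x\in X$ and $s\in[1,\eps^{-2}]\cup\{\infty\}$,
\begin{gather*}
\pn{m_s(x)-W_s(x)}\lesssim\hbar^{1/2},\\
\pn{F_s(x)-F_s^0(x)}\lesssim\hbar^{7/8}\mu_s^{3/2},\qquad
\pn{F_s^0(x)}\lesssim\hbar^{1/2}\mu_s .
\end{gather*}
\end{theorem}

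\begin{proof}
We write $\cO(\alpha)$ for a random variable whose $L^p$ norm is at most
$C_p\alpha$ for every $p<\infty$. Until the last step we assume that the
deterministic function $m_1=\E w$ satisfies
\begin{equation}\label{e.boot}
\|m_1\|_\infty\le1 .
\end{equation}
Then $m_s=\cO(s^{1/4})$ by Eqs.~\eqref{e.filter}, \eqref{e.Gamma} and the
Burkholder--Davis--Gundy inequality. With $M_s:=m_s+\bar u$ and
$p_s:=M_s^2-\bar u^2-a_s$ it follows that
\begin{equation}\label{e.Mp}
\hbar M_s=\cO(\hbar^{1/2}s^{1/4}),\qquad\hbar p_s=\cO(\hbar^{1/2}s^{1/2}).
\end{equation}
We drop the subscript $s$ where it is clear.

\textbf{Step 1. An approximate martingale.} Define
\begin{align*}
P_s&:=3\sqrt\hbar\,u(m^2-a_s)+\hbar(m^3-3a_sm)+\hbar^2b_sM,\\
Q_s(x)&:=-9\hbar^2M(x)\int G(x,z)^2p(z)\,dz-6\hbar^2\cL_sM(x).
\end{align*}
For fixed $X$, $P_s\to N$ and $Q_s\to0$ in $L^2$ as $s\to\infty$. Let
$\Sigma:=\Gamma\Gamma-T$ and $P':=3\hbar p+\hbar^2b_s=\cO(\hbar^{1/2}s^{1/2})$.
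Since $\partial_sa_s(x)=T(x,x)$, It\^o's formula gives
\begin{equation}\label{e.dP}
dP(x)=P'(x)\,dm(x)+\big(3\hbar\,\Sigma(x,x)+\hbar^2\partial_sb_s(x)\big)M(x)\,ds .
\end{equation}
The sum $\hbar^2b_sM-6\hbar^2\cL_sM$ equals
$\hbar^2bM(x)-6\hbar^2\int G(x,z)^3M(z)\,dz$. Its drift is
\begin{equation}\label{e.sunset}
18\hbar^2\int G(x,z)^2T(x,z)M(z)\,dz .
\end{equation}
As $dp(z)=2M(z)\,dm(z)+\Sigma(z,z)\,ds$, the first term of $Q$ has drift
\begin{multline*}
18\hbar^2M(x)\int G(x,z)T(x,z)p(z)\,dz\\
-9\hbar^2\int G(x,z)^2\big[M(x)\Sigma(z,z)+2M(z)(T+\Sigma)(x,z)\big]dz .
\end{multline*}
The term with $T$ in the last line cancels Eq.~\eqref{e.sunset}. [This is the
second order mass renormalization.] So the drift of $P+Q$ is
\begin{align}
e_s(x):={}&3\hbar M(x)\Big[\Sigma(x,x)+6\hbar\int G(x,z)T(x,z)p(z)\,dz\Big]\nonumber\\
&-9\hbar^2\int G(x,z)^2\big[M(x)\Sigma(z,z)+2M(z)\Sigma(x,z)\big]dz .\label{e.e}
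\end{align}
Let $R_s:=F_s-P_s$ and $e_*:=\sup_x\pn{\int_1^\infty|e_r(x)|\,dr}$. Since $F$ is
a martingale with the same limit as $P+Q$,
\begin{equation}\label{e.RQ}
\pn{R_s(x)-Q_s(x)}\le e_* .
\end{equation}

\textbf{Step 2. A bound on $R$.} Let $\rho(s):=\sup_x\pn{R_s(x)}$, which is
finite. By Eq.~\eqref{e.Mp} the first term of $Q$ is $\cO(\hbar s^{1/4})$, and
$P=\cO(s^{3/4})$. Also $|\hbar^2\cL_s\bar u|\lesssim\hbar^{3/2}$. By
Eq.~\eqref{e.ibp},
\[
\cL_sm_s=\cL_sG_s\Big(B_s+\int_1^sm_r\,dr-P_s-R_s\Big),
\]
so Lemma~\ref{l.G} gives $\pn{\cL_sm_s(x)}\lesssim s^{1/4}+\rho(s)$. Thus
$\rho(s)\lesssim\hbar s^{1/4}+\hbar^2\rho(s)+e_*$. For small $\hbar$ we obtain
\begin{equation}\label{e.rho}
\rho(s)\lesssim\hbar s^{1/4}+e_* .
\end{equation}

\textbf{Step 3. A bound on the drift.} Let $D:=\Gamma-G$ and
$Y:=G(Z-P'\Gamma)$, with $P'$ acting by multiplication. By Eq.~\eqref{e.ibp},
$D=-GP'\Gamma-Y$. As $\int G(x,z)\,dz\le1/s$, Eq.~\eqref{e.Gamma} gives
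\begin{equation}\label{e.D}
|D|\le\cO(\hbar^{1/2}s^{-3/4})+|Y|,\qquad|Y|=\cO(s^{-1/4}).
\end{equation}
From $\Sigma=D\Gamma+GD$ and the symmetry of $D$, $\Gamma$ and $G$ we get
\begin{equation}\label{e.Sigma}
|\Sigma(x,z)|\lesssim s^{-1/4}\big(|D|(x)+|D|(z)\big).
\end{equation}
The first bracket in Eq.~\eqref{e.e} contains a cancellation. To see it put
$V:=G(3\hbar p)G$, so that
\[
|V|=\cO(\hbar^{1/2}s^{-3/4}),\qquad D+V=-Y-GP'D-\hbar^2Gb_sG .
\]
With inner products taken between the rows at $x$, the bracket equals
\[
\langle D,\Gamma+G\rangle+2\langle V,G\rangle
=\langle D+V,\Gamma+G\rangle-\langle V,D\rangle .
\]
Consider the deterministic measure
\[
\varpi_s(x,dz):=\delta_x(dz)+\big(sG_s(x,z)+\sqrt s\,G_s(x,z)^2\big)dz,
\]
whose mass is $\lesssim1$. The preceding formulas show, for $s\le r\le2s$, that
\begin{align}
|e_r(x)|&\le\cO(\hbar^{1/2})|Y_r|(x)
+\int\cO(\hbar s^{-1/2})|D_r|(z)\,\varpi_s(x,dz)
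+\cO(\hbar^{5/2}s^{-5/4}\log2s)\nonumber\\
&\le\cO(\hbar^{3/2}s^{-9/8})+\int\cO(\hbar^{1/2})|Y_r|(z)\,\varpi_s(x,dz).
\label{e.ebound}
\end{align}

\textbf{Step 4. Closing the estimates.} Define
\[
\eta(s):=s^{1/4}\sup_x\Big(\frac1s\int_s^{2s}\E\,|Y_r|(x)^2\,dr\Big)^{1/2},
\qquad\eta_*:=\sup_{s\ge1}s^{7/8}\eta(s).
\]
For fixed $X$ and $\hbar$, the kernels $G_s$ and $\Gamma_s$ are $O(1/s)$. Also
$P'$ is bounded in $L^2$, and $Z_s$ is $O(s^{-1/2})$ in $L^2$ by the
Cauchy--Schwarz inequality. Hence $\eta(s)=O(s^{-5/4})$ with a constant
depending on $X$ and $\hbar$, and so $\eta_*<\infty$.

Suppose $\zeta_r=\cO(1)$. Write $\zeta|Y|=|Y|^{7/8}\cdot\zeta|Y|^{1/8}$ and apply
H\"older's inequality with exponents $16/7$ and $16$ on the product of the
probability space with $[s,2s]$. With the second bound in Eq.~\eqref{e.D} this
gives
\begin{equation}\label{e.holder}
\pn{\int_s^{2s}|\zeta_r|\,|Y_r|(z)\,dr}\lesssim s^{3/4}\eta(s)^{7/8}
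\le\eta_*^{7/8}s^{-1/64}.
\end{equation}
Summing Eq.~\eqref{e.ebound} over dyadic $s$ we find
\begin{equation}\label{e.estar}
e_*\lesssim\hbar^{3/2}+\hbar^{1/2}\eta_*^{7/8}.
\end{equation}

The martingale part of $R$ is $(Z-P'\Gamma)\,dB$, and its drift is minus the
drift in Eq.~\eqref{e.dP}. By Eqs.~\eqref{e.D}, \eqref{e.Sigma} and
\eqref{e.holder}, the integral of this drift over $[s,2s]$ has norm
$\lesssim\hbar s^{1/4}+\hbar^{1/2}\eta_*^{7/8}$. The same bound holds for
$R_s$ and $R_{2s}$ by Eqs.~\eqref{e.rho} and \eqref{e.estar}. The It\^o
isometry therefore gives
\[
\Big(\int_s^{2s}\E\,|Z_r-P_r'\Gamma_r|(z)^2\,dr\Big)^{1/2}
\lesssim\hbar s^{1/4}+\hbar^{1/2}\eta_*^{7/8}.
\]
For $r\ge s$ we have $|Y_r|(x)\le\int G_s(x,z)|Z_r-P_r'\Gamma_r|(z)\,dz$. It
follows that
\[
\eta(s)\lesssim s^{-5/4}\big(\hbar s^{1/4}+\hbar^{1/2}\eta_*^{7/8}\big),
\]
and so $\eta_*\lesssim\hbar+\hbar^{1/2}\eta_*^{7/8}$. As $\eta_*$ is finite, we
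conclude that
\begin{equation}\label{e.closed}
\eta_*\lesssim\hbar,\qquad\rho(s)\lesssim\hbar s^{1/4},\qquad
\int_1^\infty\E\,|D_s|(x)^2\,ds\lesssim\hbar .
\end{equation}

\textbf{Step 5. Conclusion.} Since $h_1=0$, we have $m_1=-G_1(P_1+R_1)$. Thus
Eq.~\eqref{e.boot} implies $\|m_1\|_\infty\le C\sqrt\hbar\le\frac12$. Now
replace $u$ by $\theta u$ with $0\le\theta\le1$. Then $m_1$ is continuous in
$\theta$ and vanishes at $\theta=0$ by symmetry. So Eq.~\eqref{e.boot} holds for
all $\theta$.

The first estimate of the theorem follows from Eq.~\eqref{e.closed} and
$m_s-W_s=m_1+\int_1^sD_r\,dB_r$. For the second we write
\[
F_s-F_s^0=3\sqrt\hbar\,u(m-W)(m+W)+\hbar(m^3-3a_sm)+\hbar^2b_sM+R_s,
\]
where $R_\infty=0$. For the stated values of $s$ we claim that
\[
m_s,\,W_s=\cO(\mu_s^{1/2}),\qquad|a_s|\lesssim\mu_s,\qquad|b_s|\lesssim\log2\mu_s .
\]
Only $s=\infty$ is new. The bounds on $W_\infty$, $a$ and $b$ follow from item 1
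of Lemma~\ref{l.C}. The bound on $w$ holds because Eq.~\eqref{e.DSS} gives
$\partial_\theta^2\log\E e^{\theta w(x)}\le S_1(0)\lesssim1/\eps$ for all real
$\theta$. H\"older's inequality now gives
$\pn{(m-W)(m+W)}\lesssim\pn{m-W}^{3/4}\mu_s\lesssim\hbar^{3/8}\mu_s$, and the
other three terms have norm $\lesssim\hbar\mu_s^{3/2}$. This proves the second
estimate. The third follows at once from the claim.
\end{proof}

\section{Asymptotics of the Ground States}\label{s.ground}

In the Hamiltonian limit $G_1((0,x),(\tau,y))$ tends to the kernel
$\cG_\tau(x,y)$ of $e^{-\tau\omega_u}/(2\omega_u)$. Define
\begin{equation}\label{e.I}
I(u,v):=18\int_0^\infty\tau\iint(uv)(x)\,(uv)(y)\,\cG_\tau(x,y)^2\,dx\,dy\,d\tau .
\end{equation}
By Lemma~\ref{l.C}, $I(u,v)\lesssim\|uv\|_2^2$.

\begin{proposition}\label{p.force}
For every real function $v$ on $\Lambda$,
\[
\Big|\,\|K_u^{-1}N(v)\Theta_u\|^2-\hbar I(u,v)\Big|
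\lesssim\hbar^{5/4}\|v\|_{H^2}^2 .
\]
\end{proposition}

\begin{proof}
Assume $\|v\|_{H^2}=1$. For $x,y\in X$ and a function $\psi$ on $X$ let
\begin{align*}
\kappa(x,y)&:=\Cov(N(x),N(y))-18\hbar\,u(x)u(y)G_1(x,y)^2,\\
\kappa[\psi]&:=\beta^{-1}\iint_{X\times X}\psi(x-y)v(x)v(y)\kappa(x,y)\,dx\,dy .
\end{align*}
For $s\in[1,\eps^{-2}]\cup\{\infty\}$ we split $\kappa=\kappa_s'+\kappa_s''$,
where
\begin{align*}
\kappa_s'(x,y)&:=\Cov(F_s(x),F_s(y))-\Cov(F_s^0(x),F_s^0(y)),\\
\kappa_s''(x,y)&=\E\Cov_s(N(x),N(y))
-18\hbar\,u(x)u(y)\,G_s(x,y)\,(2G_1-G_s)(x,y).
\end{align*}
Notice that $\kappa_1'=0$ and $\kappa_\infty''=0$. Theorem~\ref{t.coupling}
gives
\begin{equation}\label{e.k1}
|\kappa_s'[\psi]|\lesssim\hbar^{11/8}\mu_s^3\|\psi\|_1 .
\end{equation}
Suppose that $s<\infty$ and that $\psi$ is the restriction of a smooth function
supported in $|z|\ge d\ge10\eps$. Use Eq.~\eqref{e.ibp2}, move both operators
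$G_s^{-1}$ onto $\psi(x-y)v(x)v(y)$, and bound $\Gamma_s$ by $S_s$. By
Lemmas~\ref{l.C} and \ref{l.S} this gives
\begin{equation}\label{e.k2}
|\kappa_s''[\psi]|\lesssim s^2\|\psi\|_{C^4}\int_{|z|\ge d/2}(S_s+C_1C_s)
\lesssim s^2\|\psi\|_{C^4}e^{-\gamma\mu_sd/2},
\end{equation}
where $C_1C_s$ is the pointwise product.

Take a Whitney partition of unity $\{\chi_q\}$ of $(0,\infty)\times(\R/L\Z)^2$
with bounded overlap. Each $\chi_q\ge0$ is supported in a cube of side
$r=r_q\le1$ on which $r\asymp\min(\tau,1)$, and
$\|\chi_q\|_{C^4}\lesssim r^{-4}$. If $d=d_q$ is the distance from the cube to
the origin, then $d\gtrsim r$ and $|z|\asymp d$ on the cube. Let
$\psi_q:=\tau\chi_q$. Since $K_u^{-2}=\int_0^\infty\tau e^{-\tau K_u}d\tau$ on
$\Theta_u^\perp$, Eq.~\eqref{e.FK} shows that the quantity to be estimated is
the sum over $q$ of the Hamiltonian limits of $\kappa[\psi_q]$.

For each cube put $\ell:=10(\hbar r)^{-1/40}$ and choose
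\[
s=1\ \text{ if }d\ge\ell,\qquad s=(\ell/d)^2\ \text{ if }\eps\ell\le d<\ell,
\qquad s=\infty\ \text{ if }d<\eps\ell .
\]
In the first two cases $d\ge10\eps$ and $\mu_sd=\max(d,\ell)$. Hence
Eq.~\eqref{e.k2} gives $|\kappa_s''[\psi_q]|\lesssim(\hbar r)^{10}e^{-cd}$, and
these bounds sum to $O(\hbar^{10})$. The term $\kappa_s'$ occurs only when
$d<\ell$, and then
\[
\mu_s^3\le\ell^3(d\vee\eps)^{-3}\lesssim\ell^5(d\vee\eps)^{-3}(1+d)^{-2}.
\]
By Eq.~\eqref{e.k1} its total contribution is bounded by a constant times
\[
\hbar^{\frac{11}8-\frac18}\int_{(0,\infty)\times\Lambda}
\frac{\tau\,(\tau\wedge1)^{-1/8}}{(|z|\vee\eps)^3(1+|z|)^2}\,dz
\lesssim\hbar^{5/4}.\qedhere
\]
\end{proof}

\begin{theorem}\label{t.ground}
We have $|\langle\varphi(x)\rangle_{\Theta_u}|\lesssim\sqrt\hbar$. If
$\|f\|_1+\|\Delta f\|_1+\|f\|_{H^2}\lesssim1$ and $\|v\|_{H^2}\lesssim1$, then
\begin{align}
\langle e^{i\varphi(f)}\rangle_{\Theta_u}
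&=e^{-\frac14\langle f,\omega_u^{-1}f\rangle}+O(\hbar^{1/4}),\label{e.g1}\\
\|\varphi(f)\Theta_u\|^2&=\tfrac12\langle f,\omega_u^{-1}f\rangle+O(\hbar^{1/4}),
\label{e.g2}\\
\|\pi(f)\Theta_u\|^2&=\tfrac12\langle f,\omega_uf\rangle+O(\hbar^{1/4}),
\label{e.g3}\\
\big\|\tfrac d{d\theta}\big|_0\Theta_{u+\theta v}\big\|^2&=I(u,v)+O(\hbar^{1/4}),
\label{e.g4}
\end{align}
uniformly in $\Lambda$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t.coupling}, the integrals of $w$ and $W_\infty$ against $f$
over a time slice differ by $O(\sqrt\hbar\|f\|_1)$ in $L^2$. This proves the
bound on the mean and Eqs.~\eqref{e.g1} and \eqref{e.g2}.
Equation~\eqref{e.g4} follows from Eq.~\eqref{e.dTheta} and
Proposition~\ref{p.force}.

For Eq.~\eqref{e.g3} let $k:=\omega_u^2f$. In the Hamiltonian limit the
covariance of $\langle w_0,k\rangle$ and $\langle w_\tau,k\rangle$ is
$\langle k,\cG_\tau k\rangle+O(\sqrt\hbar)$. Both this covariance and
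$\langle k,\cG_\tau k\rangle$ are $O(e^{-\gamma\tau})$ by Eq.~\eqref{e.DSS} and
Lemmas~\ref{l.C} and \ref{l.S}. Integrating against $\tau\,d\tau$ gives
\[
\|K_u^{-1}\varphi(k)\Theta_u\|^2=\tfrac12\langle k,\omega_u^{-3}k\rangle
+O(\hbar^{1/4})=\tfrac12\langle f,\omega_uf\rangle+O(\hbar^{1/4}).
\]
The other term in Eq.~\eqref{e.piTheta} has norm $O(\sqrt\hbar)$ by
Proposition~\ref{p.force}.
\end{proof}

The following bound of a familiar type will be used for the unbounded
observables.

\begin{lemma}\label{l.phi}
For small $\hbar$, $\Phi(f)^2\lesssim\|f\|_2^2(H_\hbar+1)$.
\end{lemma}

\begin{proof}
Let $\|f\|_2=1$ and let $\lambda(\theta)$ be the lowest eigenvalue of
$H-\theta\varphi(f)$. By symmetry $\lambda(0)=\lambda'(0)=0$. By second order
perturbation theory, $-\lambda''(\theta)$ is the Euclidean covariance of
$\varphi(f)$ in the external field $\theta f$, integrated over time
differences. Equation~\eqref{e.DSS} and $\|S_1\|_1\lesssim1$ bound it by a
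constant. Hence $H\ge\theta\varphi(f)-C\theta^2$ for all $\theta$.

Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\chi(\cdot-k)^2=1$, and let
$\chi_k:=\chi(\varphi(f)-k)$. The IMS localization formula gives
$H\ge\sum_k\chi_kH\chi_k-C'$. Taking $\theta=k/(2C)$ in the $k$th term shows
that $\varphi(f)^2\lesssim H+1$. Now multiply by $\hbar$.
\end{proof}

\section{The Limiting Quadratic Dynamics}\label{s.fock}

Let $\mathcal F$ be the symmetric Fock space over $L^2(\R^2)$, with vacuum
$\Omega$, number operator $\mathcal N$ and Segal field
$\Xi(z):=(\mathfrak a(z)+\mathfrak a^*(z))/\sqrt2$. For $u\in C_c^\infty(\R^2)$
define $\omega_u$, $\cG_\tau$ and $I(u,v)$ by the same formulas as on the
lattice, and let
\[
\varphi_u(f):=\Xi(\omega_u^{-1/2}f),\qquad\pi_u(f):=\Xi(i\omega_u^{1/2}f).
\]
For $u=0$ these are the free fields.

Let $u(t,x)$ be smooth with compact support in $J\times\R^2$, where $J$ is a
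compact interval. We write $\omega$, $\varphi_u$, $\pi_u$ for the operators at
$u(t)$, and put $\mathsf r_t:=\omega^{-1/2}\partial_t(\omega^{1/2})$. With
$\mathsf v:=\partial_t\omega^2=6u\dot u$ we have
\[
\partial_t(\omega^{1/2})=c\int_0^\infty\lambda^{1/4}
(\omega^2+\lambda)^{-1}\mathsf v\,(\omega^2+\lambda)^{-1}d\lambda .
\]
In two dimensions the Hilbert--Schmidt norm of
$\mathsf v(\omega^2+\lambda)^{-1}$ is $O((1+\lambda)^{-1/2})$. So $\mathsf r_t$
is a continuous family of real Hilbert--Schmidt operators. In a real
orthonormal basis define the skew symmetric operator
\[
\cD_t:=\tfrac12\sum_{j,k}(\mathsf r_t)_{jk}
(\mathfrak a_j\mathfrak a_k-\mathfrak a_j^*\mathfrak a_k^*)
+\tfrac12d\Gamma(\mathsf r_t-\mathsf r_t^*),
\]
where $d\Gamma$ denotes second quantization.

\begin{lemma}\label{l.D}
We have $\partial_t\varphi_u(f)=-[\cD_t,\varphi_u(f)]$,
$\partial_t\pi_u(f)=-[\cD_t,\pi_u(f)]$, and $\|\cD_t\Omega\|^2=I(u,\dot u)$.
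\end{lemma}

\begin{proof}
For real $g$ the commutation relations give
$[\cD,\Xi(g)]=\Xi(\mathsf rg)$ and $[\cD,\Xi(ig)]=-\Xi(i\mathsf r^*g)$. These
imply the first two identities. Next,
$\mathsf r+\mathsf r^*=\omega^{-1/2}\dot\omega\,\omega^{-1/2}$ and
$\dot\omega=\int_0^\infty e^{-\tau\omega}\mathsf v\,e^{-\tau\omega}d\tau$.
Therefore
\[
\|\cD\Omega\|^2=\tfrac18\|\mathsf r+\mathsf r^*\|_{HS}^2
=\tfrac12\int_0^\infty\tau\operatorname{tr}(\cG_\tau\mathsf v\,\cG_\tau\mathsf v)\,d\tau
=I(u,\dot u).\qedhere
\]
\end{proof}

For $\sigma\in\{0,1\}$ and $f_0,g_0\in C_c^\infty(\R^2)$ let
\begin{equation}\label{e.K}
\mathcal K_t:=\sigma\,d\Gamma(\omega_{u(t)})-i\cD_t
+\varphi_{u(t)}(f_0)+\pi_{u(t)}(g_0).
\end{equation}
Since $\omega_u-\omega_0$ is bounded, $\mathcal K_t-\sigma d\Gamma(\omega_0)$
maps the subspace $\{\mathcal N\le k\}$ into $\{\mathcal N\le k+2\}$ with norm at
most $C(k+1)$, continuously in $t$. As is standard for such quadratic
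Hamiltonians, the Dyson series in the interaction picture converges on finite
particle vectors for short times. It defines a unitary propagator
$\mathcal U(t,t_0)$, under which the fields obey their linear Heisenberg
equations. Suppose $f_0=g_0=0$. Then by Lemma~\ref{l.D} the fields
$\hat\varphi:=\mathcal U^*\varphi_{u(t)}\mathcal U$ and
$\hat\pi:=\mathcal U^*\pi_{u(t)}\mathcal U$ satisfy
\begin{equation}\label{e.heis}
\partial_t\hat\varphi(f)=\sigma\hat\pi(f),\qquad
\partial_t\hat\pi(f)=-\sigma\hat\varphi(\omega_{u(t)}^2f).
\end{equation}

\begin{lemma}[Uniqueness of weak solutions]\label{l.unique}
Let $\chi:J\to\mathcal F$ be bounded and weakly continuous. Suppose that for
all $f\in C_c^\infty(\R^2)$ the vectors
$\zeta_t:=e^{i\varphi_{u(t)}(f)}\Omega$ satisfy
\begin{equation}\label{e.weak}
\tfrac d{dt}\langle\chi(t),\zeta_t\rangle
=\langle\chi(t),i\mathcal K_t\zeta_t+\dot\zeta_t\rangle .
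\end{equation}
Then $\chi(t)=\mathcal U(t,t_0)\chi(t_0)$.
\end{lemma}

\begin{proof}
We have $d\Gamma(\omega_u)\zeta_t=e^{i\varphi_u(f)}(\pi_u(f)+\frac12\|f\|^2)\Omega$.
So the integrated form of Eq.~\eqref{e.weak} extends by continuity to real
$f\in H^{1/2}$, and its integrand is continuous in $t$. Given a real
$g\in H^1$ and a time $t'$, take $f=\omega_{u(t')}^{1/2}g$. Then
$\zeta_{t'}=\zeta:=e^{i\Xi(g)}\Omega$. As $\zeta_t$ is norm differentiable and
$\chi$ is weakly continuous, we obtain at $t=t'$, and hence at every time,
\[
\tfrac d{dt}\langle\chi(t),\zeta\rangle=\langle\chi(t),i\mathcal K_t\zeta\rangle .
\]
Replacing $g$ by $\theta g$ and differentiating at $\theta=0$ extends this
identity to $\zeta=\Xi(g)^k\Omega$. These vectors span the algebraic Fock space
over $H^1$, which is invariant under $e^{-it\,d\Gamma(\omega_0)}$.

Let $\chi'(t):=\chi(t)-\mathcal U(t,t_0)\chi(t_0)$. In the interaction picture
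we find
\[
\|1_{\mathcal N\le k}\chi'(t)\|\le C(k+1)
\Big|\int_{t_0}^t\|1_{\mathcal N\le k+2}\chi'(r)\|\,dr\Big| .
\]
After $l$ iterations the right side is at most a constant times
\[
(C|t-t_0|)^l\,(k+1)(k+3)\cdots(k+2l-1)/l!,
\]
which tends to zero if $|t-t_0|<1/(2C)$. Repeating the argument covers $J$.
\end{proof}

\section{Convergence of the Fluctuation Dynamics}

We now fix a sequence $(\hbar_n,\Lambda_n)$ realizing the joint limit. The
Hilbert spaces vary with $n$, and we compare them in the manner of Kuwae and
Shioya \cite{KS}.

\begin{definition}
A \textbf{background} with limit $u\in C_c^\infty(\R^2)$ is a sequence of
functions $u_n$ on $\Lambda_n$ which satisfy Eq.~\eqref{e.ustar} with a common
$u_*$, and for which $\|u_n-u\|_\infty\to0$. A \textbf{path of backgrounds} is
a family $u_n(t)$, $t\in J$, of backgrounds with a common $u_*$, with limit
$u(t)$ as in Section~\ref{s.fock}. We require that $u_n$ is $C^1$ in $t$, that
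$\sup_{n,t}\|\dot u_n\|_{H^2}<\infty$, and that $\|\dot u_n-\dot u\|_2\to0$ for
each $t$.
\end{definition}

\begin{lemma}\label{l.gauss}
For a path of backgrounds and $f\in C_c^\infty(\R^2)$, the quantities
$\langle f,\omega_{u_n}^{\pm1}f\rangle$ and $I(u_n,\dot u_n)$ converge to their
continuum values, boundedly in $t$.
\end{lemma}

\begin{proof}
Let $s=1+3u_*^2$ and work on $\R\times\Lambda_n$. The kernel $C_s$ converges to
its continuum version away from the origin, since the heat kernels converge.
By item 1 of Lemma~\ref{l.C} it also converges in $L^1\cap L^2$. The series
\[
G_1=\sum_{k\ge0}C_s\big((3u_*^2-3u_n^2)C_s\big)^k
\]
converges geometrically, uniformly in $n$, and each term converges as
$n\to\infty$. So $\cG_\tau(x,y)$ converges pointwise for $(\tau,x)\ne(0,y)$, and
it is dominated by $C|z|^{-1}e^{-\gamma|z|}$ with $z=(\tau,x-y)$. The claims
follow by dominated convergence. Here we use
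$\langle f,\omega f\rangle=\langle\omega^2f,\omega^{-1}f\rangle$ and
$u_n\dot u_n\to u\dot u$ in $L^2$.
\end{proof}

Let $\mathcal T$ be the span of the functions $e^{i\varphi(f)}$ with
$f\in C_c^\infty(\R^2)$. For $A\in\mathcal T$ let $A_u$ be the operator on
$\mathcal F$ obtained by replacing $\varphi$ with $\varphi_u$. The vectors
$A_u\Omega$ are dense in $\mathcal F$. By Eq.~\eqref{e.g1} and
Lemma~\ref{l.gauss},
\begin{equation}\label{e.iso}
\langle A\Theta_{u_n},A'\Theta_{u_n}\rangle\longrightarrow
\langle A_u\Omega,A_u'\Omega\rangle\qquad\text{for }A,A'\in\mathcal T .
\end{equation}

\begin{definition}
A bounded sequence $\chi_n\in L^2(\R^{\Lambda_n})$ \textbf{converges weakly}
over the background $(u_n)$ to $\chi\in\mathcal F$ if
$\langle\chi_n,A\Theta_{u_n}\rangle\to\langle\chi,A_u\Omega\rangle$ for all
$A\in\mathcal T$. It \textbf{converges strongly} if in addition
$\|\chi_n\|\to\|\chi\|$.
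\end{definition}

By Eq.~\eqref{e.iso}, every bounded sequence has a weakly convergent
subsequence, and strong convergence implies
\begin{equation}\label{e.strong}
\|\chi_n-A\Theta_{u_n}\|\longrightarrow\|\chi-A_u\Omega\|
\qquad\text{for }A\in\mathcal T .
\end{equation}
Hence the inner product of a weakly and a strongly convergent sequence tends
to the inner product of the limits. Multiplication by $e^{i\varphi(f)}$
preserves both kinds of convergence.

\begin{lemma}\label{l.strong}
For $f\in C_c^\infty(\R^2)$, the vectors $\varphi(f)\Theta_{u_n}$ and
$\pi(f)\Theta_{u_n}$ converge strongly to $\varphi_u(f)\Omega$ and
$\pi_u(f)\Omega$. Along a path of backgrounds put
$\Theta_n(t):=\Theta_{u_n(t)}$. Then for every step function
$A:J\to\mathcal T$,
\begin{equation}\label{e.dotstrong}
\int_J\|\dot\Theta_n-A\Theta_n\|^2dt\longrightarrow
\int_J\|\cD_t\Omega-A_{u(t)}\Omega\|^2dt .
\end{equation}
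\end{lemma}

\begin{proof}
By Theorem~\ref{t.ground} and Lemmas~\ref{l.D} and \ref{l.gauss}, the norms of
$\varphi(f)\Theta_n$, $\pi(f)\Theta_n$ and $\dot\Theta_n$ converge boundedly to
those of $\varphi_u(f)\Omega$, $\pi_u(f)\Omega$ and $\cD_t\Omega$. It remains to
find the limits of their inner products with $A\Theta_n$.

For $\varphi(f)\Theta_n$ this follows from the convergence in law in
Eq.~\eqref{e.g1} and the bound on second moments. Since $\Theta_n$ is real,
\[
\langle\partial_f\Theta_n,A\Theta_n\rangle
=-\tfrac12\langle\Theta_n,(\partial_fA)\Theta_n\rangle,\qquad
\langle\dot\Theta_n,A\Theta_n\rangle
=\tfrac12\tfrac d{dt}\langle\Theta_n,A\Theta_n\rangle
\]
for fixed $A\in\mathcal T$. The same identities hold in $\mathcal F$, with
$i\pi_u(f)\Omega$ in place of $\partial_f\Theta_n$ and $\cD_t\Omega$ in place of
$\dot\Theta_n$. [For the second one, use $\partial_tA_u=-[\cD_t,A_u]$ and the
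fact that $\cD_t\Omega$ is real in the Gaussian representation.] We integrate
the second identity over the intervals on which the step function is constant.
Equation~\eqref{e.iso} then completes the proof.
\end{proof}

\begin{theorem}\label{t.conv}
Let $u_n(t)$ be a path of backgrounds, $\sigma\in\{0,1\}$ and
$f_0,g_0\in C_c^\infty(\R^2)$. Let $\chi_n(t)$ be continuous unit vectors which
satisfy
\[
i\dot\chi_n=\big(\sigma K_{u_n(t)}+\varphi(f_0)+\pi(g_0)\big)\chi_n
\]
when tested against Schwartz functions. Suppose $\chi_n(t_0)$ converges
strongly over $(u_n(t_0))$ to $\chi_0$. Then for each $t\in J$, $\chi_n(t)$
converges strongly over $(u_n(t))$ to $\mathcal U(t,t_0)\chi_0$.
\end{theorem}

\begin{proof}
Since $K_{u_n}\Theta_n=0$, we have
$K_{u_n}e^{i\varphi(f)}\Theta_n=e^{i\varphi(f)}(\pi(f)+\frac12\|f\|^2)\Theta_n$.
Therefore
\begin{equation}\label{e.weakn}
\tfrac d{dt}\langle\chi_n,e^{i\varphi(f)}\Theta_n\rangle
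=\big\langle\chi_n,e^{i\varphi(f)}(i\,\mathsf l\,\Theta_n+\dot\Theta_n)\big\rangle,
\end{equation}
where
\[
\mathsf l:=\sigma\big(\pi(f)+\tfrac12\|f\|^2\big)+\varphi(f_0)+\pi(g_0)
+\langle g_0,f\rangle .
\]
The right side of Eq.~\eqref{e.weakn} is bounded in $n$ and $t$ by
Theorem~\ref{t.ground}. Apply the Arzel\`a--Ascoli theorem for a countable
dense set of $f$. This shows that every subsequence has a further subsequence
along which $\chi_n(t)$ converges weakly for all $t$. The limit $\chi(t)$ is
bounded and weakly continuous.

We pass to the limit in the integrated form of Eq.~\eqref{e.weakn}. The term
with $\mathsf l$ converges by Lemma~\ref{l.strong}. In the other term we replace
$\dot\Theta_n$ by $A\Theta_n$, with $A$ a step function. The error is as small
as we wish by Eq.~\eqref{e.dotstrong}, since $\cD_t\Omega$ is continuous in $t$.
Now let $\zeta_t=e^{i\varphi_{u(t)}(f)}\Omega$. By Lemma~\ref{l.D},
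\[
e^{i\varphi_u(f)}\cD_t\Omega=\cD_t\zeta_t+\dot\zeta_t ,
\]
so the limiting equation is exactly Eq.~\eqref{e.weak}. Lemma~\ref{l.unique}
gives $\chi(t)=\mathcal U(t,t_0)\chi_0$. Hence the whole sequence converges
weakly. The limit is a unit vector, so the convergence is strong.
\end{proof}

\section{Proof of the main Theorems}

From now on $u$ is again the solution of Eq.~\eqref{e.KG}.

\subsection{Proof of Theorem \ref{t.main}}

The vacuum $\Omega_\Lambda=\Theta_0$ converges strongly to $\Omega$ over the
zero background. Apply Theorem~\ref{t.conv} to the path $\theta u_0$,
$0\le\theta\le1$, with $\sigma=0$, $f_0=g_0=0$ and the constant solution
$\Omega_\Lambda$. It shows that $\Omega_\Lambda$ converges strongly over the
background $u_0$ to a vector $\chi_0=\mathcal U'\Omega$, with $\mathcal U'$
unitary. By Eq.~\eqref{e.heis} with $\sigma=0$,
\begin{equation}\label{e.init}
\mathcal U'^*\varphi_{u_0}(f)\,\mathcal U'=\varphi_0(f),\qquad
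\mathcal U'^*\pi_{u_0}(f)\,\mathcal U'=\pi_0(f).
\end{equation}

By Lemma~\ref{l.frame}, the left side of Eq.~\eqref{e.main} equals
\[
\Big\langle\prod_{j=1}^k\mathcal V(t_j)^*e^{i(\varphi(f_j)+\pi(g_j))}
\mathcal V(t_j)\Big\rangle_{\Omega_\Lambda}.
\]
By Lemma~\ref{l.class}, $u_\Lambda(t)$ is a path of backgrounds on any compact
interval. Each factor in the product preserves strong convergence by
Theorem~\ref{t.conv}. For $\mathcal V(t_j)$ and its inverse we use this path
with $\sigma=1$ and $f_0=g_0=0$. For the exponentials we use the constant path
at $u_\Lambda(t_j)$, for unit time, with $\sigma=0$ and
$(f_0,g_0)=-(f_j,g_j)$. So the expectation converges to
\[
\Big\langle\prod_{j=1}^k\mathcal U(t_j,0)^*
e^{i(\varphi_{u(t_j)}(f_j)+\pi_{u(t_j)}(g_j))}\mathcal U(t_j,0)
\Big\rangle_{\mathcal U'\Omega}.
\]
Equation~\eqref{e.heis} with $\sigma=1$ is the linearized equation
\eqref{e.lin}, and Eq.~\eqref{e.init} supplies its initial data. Hence the limit
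is the right side of Eq.~\eqref{e.main}. \qed

\begin{remark}\label{r.norm}
We have shown that $\mathcal V(t)\Omega_\Lambda$ converges strongly. By
Eq.~\eqref{e.strong}, for each $t$ and $\delta>0$ there is $A\in\mathcal T$,
independent of $\hbar$ and of the cutoffs, such that in the joint limit
\[
\limsup\ \inf_{|c|=1}\big\|e^{-itH_\hbar/\hbar}\psi_\hbar
-c\,U_\hbar(u_\Lambda(t),\dot u_\Lambda(t))\,A\,\Theta_{u_\Lambda(t)}\big\|\le\delta .
\]
\end{remark}

\subsection{Proof of Theorem \ref{t.poly}}

We first locate the energy of $\psi_\hbar$. The number
$E_v-\hbar^{-1}\langle j_v,v\rangle$ is the lowest eigenvalue of
$H-\hbar^{-1/2}\varphi(j_v)$. First order perturbation theory therefore gives
\[
\tfrac d{d\theta}E_{\theta u_0}=\hbar^{-1}\langle j_{\theta u_0},u_0\rangle
-\hbar^{-1/2}\langle\varphi(\partial_\theta j_{\theta u_0})\rangle_{\Theta_{\theta u_0}} .
\]
The last term is $O(1)$ by Theorem~\ref{t.ground}. Integrating in $\theta$ shows
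that $\hbar E_{u_0}+\frac12\|u_1\|^2\to\mathcal E$. It now follows from
Eq.~\eqref{e.conj} and Theorem~\ref{t.ground} that
\[
\|(H_\hbar-\mathcal E)\,U_\hbar(u_0,u_1)A\Theta_{u_0}\|\longrightarrow0
\qquad\text{for every }A\in\mathcal T .
\]
Since $\Omega_\Lambda$ converges strongly over $u_0$, Eq.~\eqref{e.strong} shows
that it is approximated by the vectors $A\Theta_{u_0}$. Hence
$1_{(E,\infty)}(H_\hbar)\psi_\hbar\to0$, which is the first assertion.

Lemma~\ref{l.phi} and the identity $[H_\hbar,\Phi[g]]=i\hbar\,\Phi[\partial_tg]$
give, for each integer $l\ge0$,
\begin{equation}\label{e.Hbound}
\|(H_\hbar+1)^l\Phi[g]\psi\|\le C_{g,l}\|(H_\hbar+1)^{l+1}\psi\| .
\end{equation}
Let $y_t:=\sqrt\hbar\,\xi_\hbar(t;g(t,\cdot),0)$ and
$\zeta:=\int y_t\Psi_\hbar\,dt$. By Eq.~\eqref{e.Hbound} and Lemma~\ref{l.phi},
the norms $\|(H_\hbar+1)^l\zeta\|$ and $\|y_t\zeta\|$ are bounded. For
$\delta>0$,
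\[
|\langle y_t\Psi_\hbar,\zeta\rangle|\le\delta\|\zeta\|
+\|1_{|y_t|>\delta}\Psi_\hbar\|\,\|y_t\zeta\| .
\]
By Theorem~\ref{t.main}, the law of $y_t/\sqrt\hbar$ in the state $\psi_\hbar$
converges, so the last term tends to zero. Integrating over the time support
of $g$ and then letting $\delta\to0$ shows that $\|\zeta\|\to0$. It follows that
\[
\|(H_\hbar+1)^l\zeta\|^2\le\|\zeta\|\,\|(H_\hbar+1)^{2l}\zeta\|\longrightarrow0 .
\]
Together with Lemma~\ref{l.class} this says that
$(H_\hbar+1)^l(\Phi[g]-u[g])\Psi_\hbar\to0$ for every $l$. By
Eq.~\eqref{e.Hbound} we may therefore replace $\Phi[g_k]$ by $u[g_k]$ in
Eq.~\eqref{e.poly}. Induction on $k$ completes the proof. \qed

\subsection{Proof of Corollary \ref{c.cont}}

The expectations of unitary operators are bounded by one, and the polynomial
correlation functions are bounded by Eq.~\eqref{e.Hbound}. At fixed $\hbar$,
replacing $u_\Lambda$ by $u$ multiplies the left side of Eq.~\eqref{e.main} by a
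phase. By Lemma~\ref{l.class} this phase tends to one as the cutoffs are
removed. Given $\hbar_n\to0$, choose $\eps_n\le1/n$ and $L_n\ge n$ so that the
lattice quantity is within $1/n$ of the chosen limit point. Then apply
Theorem~\ref{t.main} or Theorem~\ref{t.poly} along this sequence. \qed

\end{document}
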